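\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[nohead,margin=1.0in]{geometry}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\renewcommand{\d}{\,\mathrm{d}}

\title{Recovery of Diffusion and Potential Coefficients from Hybrid Internal Data:
the Sharp H\"older Threshold $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of $D$ and $\sigma$ in $-\nabla\cdot(D\nabla u)+\sigma u=0$ from the internal data $\sigma u_i$ of quantitative photoacoustic tomography in three dimensions, and we find the exact H\"older regularity of $D$ that it requires. If $D\in C^{0,1/2}$, any two non-proportional positive illuminations, together with the boundary values of $D$, determine both coefficients. No condition on critical points is needed, and the recovery is H\"older stable when the coefficients are known near the boundary. For every $\alpha<1/2$, no finite family of illuminations determines the coefficients when $D\in C^{0,\alpha}$. Both statements rest on a sharp theorem for the scalar conductivity equation: unique continuation holds at the H\"older exponent $1/2$ and fails at every smaller one. We also show that no finite family of illuminations enforces the customary positivity condition for all smooth coefficients.\vskip5pt
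\noindent\textbf{Key words}: hybrid inverse problem, multiple coefficients, conditional stability, positivity condition, unique continuation, non-uniqueness.
\end{abstract}

\section{Introduction}\label{sec:intro}
We ask how much regularity is needed to recover a diffusion coefficient $D(x)$ and a potential $\sigma(x)$ from finitely many internal measurements excited at the boundary. Let $\Omega\subset\R^3$ be a bounded domain that is convex or has a $C^2$ boundary, and let $u_i$ solve
\begin{equation}\label{eq:pde}
\left\{\begin{aligned}
-\nabla\cdot(D\nabla u_i)+\sigma u_i&=0&&\text{in }\Omega,\\
u_i&=g_i&&\text{on }\partial\Omega,
\end{aligned}\right.\qquad i=1,\dots,m.
\end{equation}
The illuminations $g_i$ are chosen without knowledge of the medium, and the data are the functions $H_i=\sigma u_i$ in $\Omega$. The unknown pair is sought in an admissible set
\[
\A^\alpha_M=\big\{(D,\sigma)\in C^{0,\alpha}(\overline\Omega)\times L^\infty(\Omega):\ M^{-1}\le D,\sigma\le M,\ \|D\|_{C^{0,\alpha}(\overline\Omega)}\le M\big\}.
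\]

This is the diffusive model of quantitative photoacoustic tomography \cite{BU,BR}, a standard example of a hybrid inverse problem \cite{AC}. Cen and Zhou \cite{CZ} treated the related problem in which two solutions, driven by interior sources, are observed directly. There a strictly positive source yields a positivity condition in the sense of \cite{Bonito}, and stability and finite element error bounds follow. They closed with the question of the data $\sigma u_i$, for which they proposed to look for a stability estimate resting on a positivity condition that can be proved.

The customary condition for these data is $|\nabla(u_2/u_1)|>0$ \cite{BR}. Illuminations that depend on the unknown coefficients can achieve it \cite{BU}, and a version of it holds with high probability for several random illuminations \cite{ACZ}. For a fixed boundary value in three dimensions, however, some conductivity produces a critical point \cite{ABD}; see \cite{Cap} for Jacobians. Alessandrini, Di Cristo, Francini and Vessella \cite{ADFV} avoided the condition by quantitative unique continuation, and obtained H\"older stability for Lipschitz coefficients and suitably shaped illuminations.

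Below Lipschitz regularity one meets the unique continuation problem for the equation $\nabla\cdot(a\nabla w)=0$. For matrix coefficients, unique continuation holds in the Lipschitz class \cite{GL} and fails for every H\"older exponent less than one \cite{Plis,Miller,Mandache}. Those counterexamples use anisotropy in an essential way. For scalar $a$, Jeznach \cite{Jez} proved unique continuation for H\"older exponents above $2/3$. At the other end of the scale, the preprint \cite{OAI} gives bounded measurable scalar conductivities with equal boundary measurements. To our knowledge, neither the sharp exponent nor a H\"older continuous scalar counterexample was known.

In this work we show that the threshold for both problems is $1/2$.
\begin{itemize}
\item[(i)] In $\A_M^{1/2}$, two non-proportional illuminations and the boundary values of $D$ determine $(D,\sigma)$. The recovery is H\"older stable if the pair is known near $\partial\Omega$ (Theorem \ref{thm:stab}).
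\item[(ii)] For every $\alpha<1/2$ and every finite family of illuminations, two different pairs in some $\A^\alpha_M$ have identical data and agree outside a prescribed ball (Theorem \ref{thm:nonuniq}).
\item[(iii)] For scalar $a\in C^{0,1/2}$, the gradient of a nonconstant solution vanishes to finite order only (Theorem \ref{thm:ucp}). For $\alpha<1/2$, there is a scalar $a\in C^{0,\alpha}$ for which the solutions with finitely many prescribed data are all constant on one ball (Theorem \ref{thm:dead}).
\item[(iv)] For every finite family of illuminations, some smooth medium gives all ratios $u_i/u_j$ a common critical point (Theorem \ref{thm:smooth}).
\end{itemize}
Thus, for fixed illuminations, the customary positivity condition cannot be proved. It is also unnecessary, exactly down to the exponent $1/2$.

Several tools come from earlier work. The decoupling is that of \cite{BR}. The Carleman estimate is of the type used in \cite{KT}, and Lemma \ref{lem:weighted} combines the energy argument of \cite{Al,Bonito} with the commutator estimate of \cite{CET}. The alternation of Fourier modes on a torus goes back to \cite{Plis}; mode exchange by a potential appears in \cite{Meshkov,FK}. High contrast is used to shape a solution in \cite{ABD}. Controlling low modes while high modes decay is the strategy of \cite{LR}. The main new step is to drive the exchange of modes by a small scalar modulation, and to turn the resulting approximate solution into an exact one by a scalar correction.

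Section \ref{sec:stab} proves uniqueness and stability, Section \ref{sec:non} contains the counterexample, and Section \ref{sec:smooth} treats smooth coefficients. We write $W^{k,p}$ for Sobolev spaces, $(\cdot,\cdot)$ for the $L^2(\Omega)$ inner product and $\T=\R/2\pi\mathbb Z$. Solutions are real weak solutions, and $c,C$ denote positive constants that may change from line to line.

\section{Conditional stability of inversion for $C^{0,1/2}$ coefficients}\label{sec:stab}
We compare two pairs of coefficients, and mark the quantities of the second by a tilde.

\begin{assumption}\label{ass}
The data and the coefficients have the following properties.
\begin{itemize}
\item[(i)] $g_1,g_2$ are Lipschitz on $\partial\Omega$, $g_1>0$, and $g_2/g_1$ is not constant.
\item[(ii)] $(D,\sigma),(\tilde D,\tilde\sigma)\in\A^{1/2}_M$, and $D=\tilde D$ on $\partial\Omega$.
\end{itemize}
\end{assumption}

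By \cite[Chapter 8]{GT}, $u_i\in C(\overline\Omega)\cap C^{1,1/2}_{\rm loc}(\Omega)$, with bounds that are uniform on $\A^{1/2}_M$. Also $u_1\ge c>0$ uniformly. Indeed, $(\min g_1)e^{-M\zeta}$ is a subsolution if $\zeta\in W^{1,2}_0(\Omega)$ solves $-\nabla\cdot(D\nabla\zeta)=1$. Put $w=u_2/u_1=H_2/H_1$, $a=Du_1^2$ and $\mu=1/u_1$. Then $w$ is not constant, and
\begin{equation}\label{eq:dec}
\nabla\cdot(a\nabla w)=0,\qquad-\nabla\cdot(a\nabla\mu)=H_1,\qquad D=a\mu^2,\qquad\sigma=H_1\mu.
\end{equation}
We first bound $\nabla w$ from below in the mean. Then we recover $a$ from the first equation and $\mu$ from the second.

\subsection{Finite order of vanishing}
In this subsection $r=|x|$, $\tau\ge2$, $\psi=\tau(\sqrt r-\log r)$, and unmarked norms are $L^2$ norms. The weight $\psi$ decreases in $r$ on $(0,1)$.

\begin{lemma}\label{lem:carl}
Let $u\in W^{1,2}$ and $f,F\in L^2$ have compact support in $B_1\setminus\{0\}$, and let $\Delta u=f+\nabla\cdot F$. Then
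\[
\|r^{1/4}e^\psi\nabla u\|\le C\big(\tau^{-1/2}\|re^\psi f\|+\tau^{1/2}\|e^\psi F\|\big).
\]
\end{lemma}
\begin{proof}
Put $t=-\log r$, $v=r^{1/2}u$ and $\Gamma=(\frac14-\Delta_{S^2})^{1/2}$. On the cylinder $\R\times S^2$ the equation reads
\[
v''-\Gamma^2v=f_0+F_0'+\Gamma F_1,\qquad f_0=r^{5/2}f,
\]
where primes denote $t$-derivatives. In terms of the radial and tangential parts of $F$,
\[
F_0=-r^{3/2}F_{\rm rad},\qquad F_1=r^{3/2}\Gamma^{-1}\big(\tfrac12F_{\rm rad}+\operatorname{div}_{S^2}F_{\rm tan}\big).
\]
For each $t$, the $L^2(S^2)$ norms of $F_0$ and $F_1$ are at most $C\|r^{3/2}F\|_{L^2(S^2)}$. Moreover $\tau/2\le\psi'\le\tau$ and $\psi''=\tau r^{1/2}/4$.

Project onto a spherical harmonic, so that $\Gamma$ becomes a number $\nu\ge1/2$. Set $V=e^\psi v$, $Y=V'+(\nu-\psi')V$ and $Z=Y-e^\psi F_0$. Then
\[
Z'-(\psi'+\nu)Z=e^\psi\big(f_0+\nu(F_0+F_1)\big).
\]
Multiplying by $Z$ and integrating gives $\|Y\|\le C(\tau^{-1}\|e^\psi f_0\|+\|e^\psi F_0\|+\|e^\psi F_1\|)$. Integration by parts also gives
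\[
\|Y\|^2=\|V'\|^2+\|(\nu-\psi')V\|^2+\|\sqrt{\psi''}\,V\|^2.
\]
Since $e^\psi(|v'|+\nu|v|)\le|V'|+|(\nu-\psi')V|+2\tau|V|$, we obtain $\|r^{1/4}e^\psi(|v'|+\nu|v|)\|\le C\tau^{1/2}\|Y\|$. Sum the squares over all harmonics and use $\mathrm dx=r^3\d t\d S$.
\end{proof}

\begin{theorem}\label{thm:ucp}
Let $a\in C^{0,1/2}_{\rm loc}(\Omega)$ be positive, and let $w$ be a nonconstant solution of $\nabla\cdot(a\nabla w)=0$. For every compact $K\subset\Omega$ there are $c,N,s_0>0$ such that
\[
\|\nabla w\|_{L^2(B_s(x_0))}\ge c\,s^N\qquad\text{for all }x_0\in K,\ 0<s\le s_0.
\]
\end{theorem}
\begin{proof}
Move $x_0$ to the origin and work in a small ball $B_R$. All constants are uniform for $x_0\in K$. Let $a_\tau(x)$ be the average of $a$ against a standard mollifier of radius $|x|/\tau$ centred at $x$. Then
\[
|a-a_\tau|\le C(r/\tau)^{1/2},\qquad|\nabla a_\tau|\le C(\tau/r)^{1/2}.
\]
Let $u,f_1,F_1$ have compact support in $B_R\setminus\{0\}$, with $\nabla\cdot(a\nabla u)=f_1+\nabla\cdot F_1$. Then $\Delta u=f+\nabla\cdot F$, where
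\[
F=(1-a/a_\tau)\nabla u+F_1/a_\tau,\qquad f=f_1/a_\tau+\nabla(1/a_\tau)\cdot(a\nabla u-F_1).
\]
In Lemma \ref{lem:carl} the two terms containing $\nabla u$ contribute at most $C\|r^{1/2}e^\psi\nabla u\|$, with $C$ independent of $\tau$. We fix $R$ so small that they are absorbed. This leaves
\[
\|r^{1/4}e^\psi\nabla u\|\le C\tau^{1/2}\|e^\psi(r|f_1|+|F_1|)\|.
\]

Let $s\le R/8$, and let $\bar w$ be the mean of $w$ on $B_s$. Take $u=\chi(w-\bar w)$, where the cutoff $\chi$ equals one for $s/2\le r\le R/2$ and is supported in $s/4<r<R$. Then $f_1=a\nabla\chi\cdot\nabla w$ and $F_1=a(w-\bar w)\nabla\chi$. Poincar\'e's inequality on $B_s$ and the monotonicity of $\psi$ give
\begin{equation}\label{eq:three}
\|r^{1/4}\nabla w\|_{L^2(B_{R/4}\setminus B_s)}\le C\tau^{1/2}\big((C/s)^\tau\|\nabla w\|_{L^2(B_s)}+e^{-c\tau}\big).
\end{equation}
If $\nabla w=0$ in $B_s$, letting $\tau\to\infty$ shows that $\nabla w=0$ in $B_{R/4}$. As $\Omega$ is connected, $w$ would then be constant. Hence the continuous function $x_0\mapsto\|\nabla w\|_{L^2(B_{R/4}(x_0)\setminus B_{R/8}(x_0))}$ has a positive minimum on $K$. The left side of \eqref{eq:three} is therefore bounded below. Fixing $\tau$ so large that the last term is absorbed proves the claim with $N=\tau$.
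\end{proof}

\subsection{Stability estimate for the recovery of both coefficients}
Let $\varrho=\tilde a/a-1$ and $\Lambda=\max_{\overline\Omega}|\varrho|$.

\begin{lemma}\label{lem:weighted}
Let Assumption \ref{ass} hold. Suppose that $\Lambda>0$ and that $\{|\varrho|\ge\Lambda/4\}$ lies in a compact set $K_1\subset\Omega$. Let $K_2\subset\Omega$ be a compact neighbourhood of $K_1$, and let $N$ be given by Theorem \ref{thm:ucp} for $w$ and $K_1$. Then
\[
\Lambda^{4+8N}\le C\|\nabla(w-\tilde w)\|_{L^2(K_2)},
\]
where $C$ does not depend on $(\tilde D,\tilde\sigma)$.
\end{lemma}
\begin{proof}
Put $J=a\nabla w$ and $E=\tilde a\nabla(w-\tilde w)$. Then $\nabla\cdot J=0$ and $\nabla\cdot(\varrho J)=\nabla\cdot E$. Both $\varrho$ and $J$ are bounded in $C^{0,1/2}(K_2)$. Denote mollification at a scale $\varepsilon\le c\Lambda^2$ by a subscript. Near $K_1$ we have
\[
J_\varepsilon\cdot\nabla\varrho_\varepsilon=\nabla\cdot\big(\varrho_\varepsilon J_\varepsilon-(\varrho J)_\varepsilon+E_\varepsilon\big),\qquad
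|\varrho_\varepsilon J_\varepsilon-(\varrho J)_\varepsilon|\le C\varepsilon,\qquad|\nabla\varrho_\varepsilon|\le C\varepsilon^{-1/2}.
\]
Let $\beta(t)=(|t|-\Lambda/2)_+^2$. If $c$ is small, $\beta(\varrho_\varepsilon)$ and $\beta'(\varrho_\varepsilon)$ vanish outside $K_1$. Two integrations by parts give
\[
\int\beta(\varrho_\varepsilon)J_\varepsilon\cdot\nabla w
=\int\nabla\big(w\beta'(\varrho_\varepsilon)\big)\cdot\big(\varrho_\varepsilon J_\varepsilon-(\varrho J)_\varepsilon+E_\varepsilon\big).
\]
Removing the mollification on the left costs $C\varepsilon^{1/2}$. Hence
\[
\int\beta(\varrho)\,a|\nabla w|^2\le C\varepsilon^{1/2}+C\varepsilon^{-1/2}\|E\|_{L^2(K_2)}.
\]
On a ball of radius $c\Lambda^2$ about a maximum point of $|\varrho|$ we have $|\varrho|\ge3\Lambda/4$. By Theorem \ref{thm:ucp}, the left side is at least $c\Lambda^{2+4N}$. Take $\varepsilon^{1/2}$ to be a small multiple of $\Lambda^{2+4N}$.
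\end{proof}

\begin{theorem}\label{thm:stab}
Let Assumption \ref{ass} hold, and put $\delta=\sum_{i=1}^2\|H_i-\tilde H_i\|_{L^2(\Omega)}$. If $\delta=0$, then $(D,\sigma)=(\tilde D,\tilde\sigma)$. If the two pairs agree outside a compact set $K\subset\Omega$, then
\[
\|D-\tilde D\|_{L^2(\Omega)}+\|\sigma-\tilde\sigma\|_{L^2(\Omega)}\le C\delta^\theta,
\]
where $C$ and $\theta>0$ depend only on $\Omega,K,M,g_1,g_2$ and $(D,\sigma)$.
\end{theorem}
\begin{proof}
Subtract the second equations in \eqref{eq:dec} and test with $\mu-\tilde\mu\in W_0^{1,2}(\Omega)$. This gives $\|\mu-\tilde\mu\|_{W^{1,2}(\Omega)}\le C(\Lambda+\delta)$. By the last two identities in \eqref{eq:dec}, it remains to bound $\Lambda$.

Let $\delta=0$, so that $w=\tilde w$. The function $\varrho$ is continuous on $\overline\Omega$ and vanishes on $\partial\Omega$. If $\Lambda>0$, then $\{|\varrho|\ge\Lambda/4\}$ is compact in $\Omega$, and Lemma \ref{lem:weighted} gives a contradiction.

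For the second assertion we may assume $\delta\le1$. Fix compact sets $K_1,K_2\subset\Omega$ that are neighbourhoods of $K$ and $K_1$, respectively. In $\Omega\setminus K$ the function $u_1-\tilde u_1$ solves the homogeneous equation and has $L^2$ norm at most $M\delta$. It vanishes on $\partial\Omega$. Local boundedness up to the boundary \cite[Theorems 8.17 and 8.25]{GT} gives $|\varrho|\le C_1\delta$ outside $K_1$. So either $\Lambda\le4C_1\delta$, or Lemma \ref{lem:weighted} applies. Finally, $\|w-\tilde w\|_{L^2(\Omega)}\le C\delta$, and $w-\tilde w$ is bounded in $C^{1,1/2}$, hence in $W^{5/4,2}$, near $K_2$. Interpolation yields $\|\nabla(w-\tilde w)\|_{L^2(K_2)}\le C\delta^{1/5}$. The estimate follows with $\theta=1/(20+40N)$.
\end{proof}

\section{Non-uniqueness below the exponent $1/2$}\label{sec:non}
The obstruction to uniqueness is a region that none of the solutions can see.

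\begin{theorem}\label{thm:dead}
Let $0<\alpha<1/2$, and let $B\Subset\Omega$ be a ball. For $i=1,\dots,m$, let $g_i\in W^{1/2,2}(\partial\Omega)$, and let $f_i\in L^2(\Omega)$ vanish in $B$. There are a positive scalar $a\in C^{0,\alpha}(\overline\Omega)$, equal to one outside $B$, and a ball $B'\subset B$ such that all the solutions of
\begin{equation}\label{eq:cond}
-\nabla\cdot(a\nabla w_i)=f_i\quad\text{in }\Omega,\qquad w_i=g_i\quad\text{on }\partial\Omega
\end{equation}
are constant in $B'$.
\end{theorem}

A change of $a$ inside a ball on which a solution is constant does not affect that solution. So the theorem follows by applying the next statement $m$ times, in nested balls.
\begin{itemize}
\item[(P)] Let $a_0\in C^{0,\alpha}(\overline\Omega)$ be positive and smooth in $B$, and let $(f,g)$ be one pair of data as above. One can change $a_0$ on a compact subset of $B$, keeping it positive and in $C^{0,\alpha}$, so that in some smaller ball the coefficient is smooth and the solution is constant.
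\end{itemize}
We prove (P) in three steps. We may assume $1/4<\alpha<1/2$.

\paragraph{Coordinates.}
In cylindrical coordinates $(r,y_2,x_3)$ the Euclidean metric is $r^2(g_{\mathbb H}+\mathrm dy_2^2)$, where $g_{\mathbb H}=r^{-2}(\mathrm dr^2+\mathrm dx_3^2)$ is the hyperbolic metric. In geodesic polar coordinates about $(r,x_3)=(1,0)$ we have $g_{\mathbb H}=\mathrm d\rho^2+\sinh^2\!\rho\,\mathrm dy_1^2$. Let $\sinh\rho_*=1$ and $z=\rho_*-\rho$. The sets $\{z>\text{const}\}$ are nested solid tori. After a translation and a dilation, $\{z\ge-1\}\subset B$. We call $\{z\ge0\}$ the \emph{core}, and use ``left'' and ``right'' for smaller and larger $z$.

Choose a smooth positive function $\varkappa$ on $\{z\ge-1\}$ such that $r\varkappa$ depends only on $\rho$ and equals $1/\sinh\rho$ for $z\le0$. For $a=\varkappa b$ and $-1<z<0$,
\[
a\nabla u\cdot\nabla\varphi\d x=b\,\langle u,\varphi\rangle\d y\d z,\qquad
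\langle u,\varphi\rangle=p_1(z)u_{y_1}\varphi_{y_1}+p_2(z)u_{y_2}\varphi_{y_2}+u_z\varphi_z.
\]
Here $y\in\T^2$, $p_1=\sinh^{-2}\!\rho$ and $p_2=1$. In particular $p_1(0)=p_2(0)=1$.

\paragraph{Parameters.}
Write $\gamma=1/\alpha=2+2\eta$, so that $0<\eta<1$. For $n\ge n_0$ put
\[
\lambda_n=n^\gamma,\quad L_n=n^{-1-\eta},\quad\ell_n=L_n/4,\quad\tau_n=n^\eta,\quad\varepsilon_n=200/n,\quad z_n=-\sum_{j\ge n}L_j.
\]
Thus $\lambda_nL_n=n\tau_n$ and $\lambda_nL_n^2=1$. The integer $n_0$ is large and depends only on $\alpha$. Until the end of the proof of (P), $C$ depends only on $\alpha$, and $X\lesssim Y$ means $X\le n^CY$. Define the layers
\[
S_n=\T^2\times\{|z-z_n|<1/\lambda_n\}\ \subset\ Q_n=\T^2\times\{|z-z_n|<\ell_n\}.
\]
Let $(s_n,P_n)=(y_1,p_1)$ for odd $n$ and $(s_n,P_n)=(y_2,p_2)$ for even $n$. Put $k_n=\lceil\lambda_n/\sqrt{P_n(z_n)}\,\rceil$. Then
\begin{equation}\label{eq:rate}
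\sqrt{P_n(z)}\,k_n=\lambda_n(1+O(L_n))\qquad\text{for }|z-z_n|\le3L_n.
\end{equation}
Let $E_n''=P_nk_n^2E_n$, with $E_n(z_n)=1$ and $E_n(z_n+\ell_n)=0$. The function $e_n=E_n(z)\cos k_ns_n$ solves the equation with $b=1$ in $Q_n$. Comparison with constant coefficients, using \eqref{eq:rate} and $\lambda_nL_n^2=1$, gives
\begin{equation}\label{eq:E}
E_n\asymp1\ \text{and}\ -E_n'\asymp\lambda_n\ \text{in }S_n,\qquad|E_n'(z_n+\ell_n)|\lesssim e^{-\lambda_n\ell_n},\qquad E_n(z_n-\ell_n)\le Ce^{\lambda_n\ell_n}.
\end{equation}
Choose smooth cutoffs $0\le\chi_n\le1$ supported in $(z_n+\ell_n,z_{n+1}-\ell_{n+1})$, equal to one on an interval of length $L_n/4$, with $|\chi_n'|\le C/L_n$. The background coefficient is
\[
b_0=1-\sum_{n\ge n_0}\varepsilon_n\chi_n(z)\cos2k_ns_n.
\]
The terms have disjoint supports, and their $C^{0,\alpha}$ norms are at most $C\varepsilon_nk_n^\alpha\le C$. Hence $b_0\in C^{0,\alpha}$. Note that $b_0=1$ in every $Q_n$ and in the core. We write $\E_G(u,\varphi)=\int_Gb_0\langle u,\varphi\rangle$ and $|u|_G=\E_G(u,u)^{1/2}$.

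The mechanism is as follows. Without modulation, $e_{n+1}$ decays faster than $e_n$ by the relative amount $\gamma/n$. The $n$th modulation accelerates the decay of $e_n$ by a larger amount and hardly affects $e_{n+1}$, so the higher mode takes over. The exchange needs a distance slightly larger than $n^{1-\gamma}$, and these distances are summable when $\gamma>2$.

\subsection{Step one: exchange of two modes}
We use the following form of Agmon's estimate.

\begin{lemma}\label{lem:agmon}
Let $G=\T^2\times I$, and let $\mathcal H\subset W^{1,2}(G)$ be a subspace invariant under multiplication by Lipschitz functions of $z$. Suppose that for $\varphi\in\mathcal H$ and almost every $z$,
\[
\int_{\T^2}b_0(p_1\varphi_{y_1}^2+p_2\varphi_{y_2}^2)\ge\nu(z)^2\int_{\T^2}b_0\varphi^2.
\]
Let $\psi(z)$ be Lipschitz, with $|\psi'|\le(1-\vartheta)\nu$ and $0<\vartheta<1$. Let $v\in\mathcal H$ satisfy $\E_G(v,\varphi)=F(\varphi)$ for $\varphi\in\mathcal H$, where $|F(\varphi)|\le F_*|\varphi|_G$ and $F(\varphi)$ depends only on the values of $\varphi$ on $\{\psi=0\}$. Then $\int_Ge^{2\psi}b_0\langle v,v\rangle\le4\vartheta^{-2}F_*^2$.
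\end{lemma}
\begin{proof}
We have
\[
\vartheta|e^\psi v|_G^2\le|e^\psi v|_G^2-\int_Gb_0\psi'^2e^{2\psi}v^2=\E_G(v,e^{2\psi}v)=F(e^\psi v)\le F_*|e^\psi v|_G.
\]
Now use $e^\psi\nabla v=\nabla(e^\psi v)-e^\psi v\nabla\psi$ and the bound on $\psi'$.
\end{proof}

Define amplitudes by $A_{n_0}=1$ and $A_{n+1}=e^{-(n+7)\tau_n}A_n$. Let $J_n=\T^2\times(z_n-1/\lambda_n,\ z_{n+1}+\ell_{n+1})$.

\begin{lemma}\label{lem:exchange}
The equation with coefficient $b_0$ has a solution $W_n$ in $J_n$, with zero mean on each torus $z=\mathrm{const}$, such that $|W_n|_{J_n}\lesssim A_n$ and
\[
|W_n-A_ne_n|_{S_n}\lesssim e^{-3\tau_n}A_n,\qquad|W_n-A_{n+1}e_{n+1}|_{S_{n+1}}\lesssim e^{-3\tau_n}A_{n+1}.
\]
\end{lemma}
\begin{proof}
We omit the index $n$ on the parameters. We shall take $W_n=A_nU+A_{n+1}V$.

\emph{The outgoing mode $U$.} Let $\phi(t)$ be even, with $\phi(t+\pi)=-\phi(t)$. For small $\varepsilon\ge0$,
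\begin{equation}\label{eq:ray}
\mathsf q(\phi):=\int_0^{2\pi}(1-\varepsilon\cos2t)\big(\phi'^2-(1+\varepsilon/2)\phi^2\big)\d t\ge0.
\end{equation}
To see this, write $\phi=\phi_1\cos t+\phi_\perp$, where $\|\phi_\perp'\|\ge3\|\phi_\perp\|$. Then $\mathsf q(\cos)=\pi(1+\varepsilon/2)\varepsilon/2$ and $\mathsf q(\phi_\perp)\ge\frac12\|\phi_\perp'\|^2$, while the cross term is $O(\varepsilon|\phi_1|\,\|\phi_\perp'\|)$. This proves \eqref{eq:ray}.

Let $\mathcal H$ consist of the functions in $W^{1,2}(J_n)$ that depend only on $(s,z)$, are even in $s$, and change sign under $s\mapsto s+\pi/k$. By \eqref{eq:ray}, the first hypothesis of Lemma \ref{lem:agmon} holds with $\nu^2=Pk^2(1+\varepsilon\chi/2)$. Let $v\in\mathcal H$ solve
\[
\E_{J_n}(v,\varphi)=-E_n'(z_n+\ell)\int_{\{z=z_n+\ell\}}\varphi\cos ks\d y\qquad(\varphi\in\mathcal H).
\]
The coefficient and the right side respect the symmetries that define $\mathcal H$, so the identity holds for all $\varphi\in W^{1,2}(J_n)$. Extend $e_n$ by zero to $z>z_n+\ell$. Then $U=e_n+v$ is a solution in $J_n$.

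By \eqref{eq:E} and the trace inequality, $F_*\lesssim e^{-\lambda\ell}$. Apply Lemma \ref{lem:agmon} with $\vartheta=L$, with $\psi=0$ for $z\le z_n+\ell$, and with $\psi'=(1-L)\nu$ beyond that point. Since $\nu\ge\lambda(1-CL)(1+\varepsilon\chi/5)$, in $S_{n+1}$ we have
\[
\psi\ge\lambda(L-\ell)+\lambda\varepsilon L/20-C=(n+10)\tau-\lambda\ell-C.
\]
Therefore
\begin{equation}\label{eq:U}
|U|_{J_n}\lesssim1,\qquad|U-e_n|_{S_n}\lesssim e^{-n\tau/4},\qquad|U|_{S_{n+1}}\lesssim e^{-(n+10)\tau}.
\end{equation}

\emph{The incoming mode $V$.} The coefficient $b_0$ does not depend on $s_{n+1}$ in $J_n$. Hence $\phi(s,z)\cos k_{n+1}s_{n+1}$ is a solution if
\[
P_n\partial_s(b_0\phi_s)+\partial_z(b_0\phi_z)=P_{n+1}k_{n+1}^2b_0\phi.
\]
Impose $\phi=1$ at the left end of $J_n$ and $\phi=0$ at its right end $z_e=z_{n+1}+\ell_{n+1}$. Then $\phi\ge0$, $\phi$ has period $\pi/k$ in $s$, and the energy of the solution is $\lesssim1$. Put
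\[
\Theta=\max_{J_n}\sqrt{P_{n+1}}\,k_{n+1}+2\max_{J_n}|\partial_zb_0/b_0|.
\]
Since $\coth\Theta(z_e-z)\le2$ wherever $\partial_zb_0\neq0$, the function $\sinh\Theta(z_e-z)$ is a subsolution. By \eqref{eq:rate}, $\Theta L\le\lambda_{n+1}L+C\le(n+\gamma)\tau+C$. The maximum principle gives
\[
\phi(\cdot,z_{n+1})\ge c\,e^{-(n+\gamma)\tau}.
\]
Divide $\phi$ by its mean at $z=z_{n+1}$, and call the resulting solution $V$.

In $Q_{n+1}$, where $b_0=1$, expand the normalized function as $\phi=\sum_q\phi_q(z)e^{2iqks}$. Then $\phi_0=E_{n+1}$. Positivity and \eqref{eq:E} give $|\phi_q|\le\phi_0\le Ce^{\lambda_{n+1}\ell_{n+1}}$ at the left end of $Q_{n+1}$. For $q\ne0$, the function $\phi_q$ vanishes at the right end and solves $\phi_q''=(4q^2P_nk^2+P_{n+1}k_{n+1}^2)\phi_q$. So it decays at a rate of at least $(|q|+1)\lambda_{n+1}$. Summing over $q\neq0$, we find
\begin{equation}\label{eq:V}
|V|_{J_n}\lesssim e^{(n+\gamma)\tau},\qquad|V-e_{n+1}|_{S_{n+1}}\lesssim e^{-n\tau/4}.
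\end{equation}
Both $U$ and $V$ have zero mean on each torus. Since $\gamma<4$, the lemma follows from \eqref{eq:U}, \eqref{eq:V} and the definition of $A_{n+1}$.
\end{proof}

\subsection{Step two: connection with the prescribed data}
We next shape the solution so that it enters the first layer close to $e_{n_0}$. We use two facts from homogenization.
\begin{itemize}
\item Every bounded, symmetric, uniformly elliptic matrix field $A$ is the $H$-limit of scalar coefficients $a^{(j)}$ with uniform positive upper and lower bounds \cite{MS}.
\item $H$-convergence is local and independent of boundary conditions. If $w_j\rightharpoonup w$ in $W^{1,2}$ and $\nabla\cdot(a^{(j)}\nabla w_j)$ is fixed, then $a^{(j)}\nabla w_j\rightharpoonup A\nabla w$ in $L^2$ \cite{MT}.
\end{itemize}
The lemma is stated for several solutions because it is needed again in Section \ref{sec:smooth}.

\begin{lemma}\label{lem:prep}
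Let $a_0$ be as in {\rm(P)}, and let $\TT\Subset B$ be an open ball or a solid torus of revolution. Let $U=(U_1,\dots,U_m)$ solve \eqref{eq:cond} with coefficient $a_0$ in $G=\Omega\setminus\overline\TT$, with zero conormal derivative on $\partial\TT$. Assume that no nontrivial linear combination of the $U_i$ is constant on $\partial\TT$. Let $\Psi\in C(\partial\TT;\R^m)$, and let $\varkappa\in C^\infty(\overline\TT)$ be positive.

Then there are $c_0\in\R^m$, $c_1>0$ and positive scalar coefficients $a_j$ with the following properties. Each $a_j$ is smooth in $B$, equals $a_0$ outside a compact subset of $B$, and is a constant multiple of $\varkappa$ in $\TT$. The traces on $\partial\TT$ of the corresponding solutions of \eqref{eq:cond} converge to $c_0+c_1\Psi$ weakly in $L^2$.

Given a compact set of functions $h$ in a finite-dimensional subspace of $C_c^\infty(\TT)$, with $|h|\le1/2$, one can also arrange that replacing $a_j$ by $(1+h)a_j$ changes these traces by $o(1)$ in $L^2$, uniformly in $h$.
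\end{lemma}
\begin{proof}
By assumption, the convex hull of $U(\partial\TT)$ has an interior point $c_0$. For small $c_1$ it contains the range of $c_0+c_1\Psi$. Divide $\partial\TT$ into small cells. In each cell, write one value of $c_0+c_1\Psi$ as a convex combination of values $U(x_q)$. Split the cell into pieces with the corresponding area fractions, and fill the pieces, up to a small area, with finitely many disjoint closed discs.

Some diffeomorphism $\Phi$ of $\partial\TT$, isotopic to the identity, maps each disc as close as we like to its point $x_q$. Indeed, one first shrinks the discs towards their centres and then moves the centres. Refining the cells makes the bounded functions $U\circ\Phi$ converge weakly to $c_0+c_1\Psi$. It remains to approximate a fixed $U\circ\Phi$ strongly in $L^2(\partial\TT)$.

Extend $\Phi$ to a diffeomorphism of $\overline G$ that is the identity outside a thin collar of $\partial\TT$. Then $U\circ\Phi$ solves the mixed problem in $G$ for the matrix
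\[
A=|\det\nabla\Phi|\,(\nabla\Phi)^{-1}(a_0\circ\Phi)(\nabla\Phi)^{-T},
\]
which equals $a_0I$ outside the collar. By the two facts above and the compactness of the trace map, we may replace $A$ in the collar by a bounded measurable, uniformly positive scalar, with an arbitrarily small change of the traces.

Now fill $\TT$ with the coefficient $\kappa(1+h)\varkappa$, where $\kappa>0$ is a constant. Compare the energy of the new solution with that of a fixed $W^{1,2}$ extension of the solution of the mixed problem. This shows that the two differ by $O(\sqrt\kappa)$ in $W^{1,2}(G)$, uniformly in $h$. Fix a small $\kappa$.

Finally, approximate the coefficient in $B\setminus\TT$ almost everywhere, with fixed positive upper and lower bounds, by functions that join $\kappa\varkappa$ and $a_0$ smoothly. The solutions converge in $W^{1,2}(\Omega)$. The convergence is uniform in $h$, because the limiting solutions form a compact subset of $W^{1,2}(\Omega)$.
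\end{proof}

We return to (P), with $m=1$ and $\TT=\{z>z_{n_0}-\ell_{n_0}\}$. If $U$ is constant on $\partial\TT$, its extension by that constant solves the original problem, and (P) holds with no change of $a_0$. Otherwise apply Lemma \ref{lem:prep} with $\Psi=\cos k_{n_0}s_{n_0}$.

By rotational symmetry, the solution in $\TT$ with coefficient $\varkappa$ and boundary value $\Psi$ is $\tilde E(z)\Psi$. The energy identity on $\{z>\text{const}\}$ shows that $\tilde E$ is positive and decreasing for $z\le0$. Hence $\tilde E/\tilde E(z_{n_0})-E_{n_0}$ vanishes at $z_{n_0}$ and lies in $[0,1]$ at $z_{n_0}+\ell_{n_0}$. It solves the same ordinary differential equation as $E_{n_0}$, so its $C^1$ norm in $S_{n_0}$ is $\lesssim e^{-n_0\tau_{n_0}/4}$.

The map from $L^2(\partial\TT)$ boundary values to solutions in $W^{1,2}(S_{n_0})$ is compact. Take $j$ large, multiply the equation by a constant, and apply an affine map to the solution. These operations only rescale and shift the data, which we still call $(f,g)$. We obtain a coefficient $a_1$, equal to $\varkappa$ in $\TT$, whose solution $W_{n_0-1}$ satisfies
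\begin{equation}\label{eq:start}
\|W_{n_0-1}-e_{n_0}\|_{W^{1,2}(S_{n_0})}\le e^{-3\tau_{n_0}}.
\end{equation}
This solution has zero flux through each torus $z=\text{const}$ in $\TT$.

Let $\bar a=a_1$ outside $\TT$ and $\bar a=\varkappa b_0$ in $\TT$. We extend the earlier notation by $\E_G(u,\varphi)=\int_G\bar a\nabla u\cdot\nabla\varphi$, and write $\E=\E_\Omega$. All estimates outside $\TT$ will be made in this energy norm, so \emph{no constant depends on $a_1$}.

Let $\zeta_n(z)$ rise smoothly from $0$ to $1$ inside $S_n$, with $|\zeta_n'|\le C\lambda_n$, and put $\zeta_{n_0-1}=1$ on $\Omega$. Define
\[
u_0=\sum_{n\ge n_0-1}(\zeta_n-\zeta_{n+1})W_n.
\]
The series converges in $W^{1,2}(\Omega)$ by Lemma \ref{lem:exchange}. Its sum equals $g$ on $\partial\Omega$ and vanishes in the core. With $Y_n=W_n-W_{n-1}$, every $\varphi\in W_0^{1,2}(\Omega)$ satisfies
\[
\E(u_0,\varphi)-(f,\varphi)=\sum_{n\ge n_0}R_n(\varphi),\qquad R_n(\varphi)=\int_{S_n}\zeta_n'\,(Y_n\varphi_z-\varphi\,\partial_zY_n)\d y\d z.
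\]
All fluxes vanish, so $R_n(1)=0$. Lemma \ref{lem:exchange}, \eqref{eq:start} and Poincar\'e's inequality in $S_n$ now give
\begin{equation}\label{eq:res}
|R_n(\varphi)|\le e^{-2\tau_n}A_n|\varphi|_{S_n},\qquad|u_0-A_ne_n|_{S_n}\le e^{-2\tau_n}A_n.
\end{equation}

\subsection{Step three: removal of the residual}
We correct the coefficient in the layers $S_n$. Fix $n$, omit it from the parameters, and let $s'$ be the angle other than $s$. Put
\[
X\varphi=\langle e_n,\varphi\rangle=E'\cos(ks)\,\varphi_z-PkE\sin(ks)\,\varphi_s.
\]
Let $\mathcal N$ be the finite-dimensional space of real solutions in $Q_n$ of the form
\[
\varphi=\sum_{0<\max(|q|,|l|)\le24k}\varphi_{q,l}(z)e^{i(qs+ls')},\qquad\varphi_{q,l}'(z_n-\ell)=0\ \text{ whenever }|q|>k/2.
\]
Let $S_n'=\T^2\times\{|z-z_n|<1/(2\lambda)\}$.

\begin{lemma}\label{lem:obs}
Every $\varphi\in\mathcal N$ satisfies $\|\varphi\|_{C^2(\overline{S_n})}\lesssim\|X\varphi\|_{L^2(S_n')}$.
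\end{lemma}
\begin{proof}
Fix $l$ and omit it. Put $B_q^\pm=E'\varphi_q'\mp PkqE\varphi_q$. The Fourier coefficients of $X\varphi$ satisfy
\begin{equation}\label{eq:ladder}
2(X\varphi)_{q+k}=B_q^++B^-_{q+2k}.
\end{equation}
If $q>k/2$, then $\varphi_q$ is a complex multiple of a positive increasing function. Since $E'<0<E$,
\[
|B_q^+|=|E'||\varphi_q'|+PkqE|\varphi_q|\ge|B_q^-|.
\]
Also $\varphi_q=0$ for $q>24k$. Descending in steps of $2k$ in \eqref{eq:ladder}, we bound $B_q^\pm$, $\varphi_q$ and $\varphi_q'$ in $L^2(S_n')$ for all $q>k/2$. Complex conjugation gives the same bounds for $q<-k/2$.

If $|q|\le k/2$, the indices $q\pm2k$ have just been treated. Then \eqref{eq:ladder} bounds $B_q^+$ and $B_q^-$, hence their sum $2E'\varphi_q'$, and so $\varphi_q'$ by \eqref{eq:E}. We have $\varphi_q''=\kappa(z)^2\varphi_q$ with $1/2\le\kappa^2\le C\lambda^2$. Testing this equation with a nonnegative cutoff in $S_n'$ bounds a weighted mean of $\varphi_q$, and thus $\varphi_q$ itself.

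All these bounds lose only powers of $n$. The differential equation extends them to $C^2$ bounds on $S_n$, whose width is $2/\lambda$. Finally, there are $O(k^2)$ modes.
\end{proof}

Let $\Omega_n$ be the part of $\Omega$ outside the solid torus $\{z\ge z_n+1/\lambda_n\}$, so that $S_n$ is its innermost layer. Let $\mathcal F_n$ be the Banach space of linear functionals on $W_0^{1,2}(\Omega)$ for which the best constant $\|F\|_n$ in $|F(\varphi)|\le\|F\|_n|\varphi|_{\Omega_n}$ is finite.

\begin{lemma}\label{lem:lin}
There is a linear map $F\mapsto(v,h,F',F'')$ from $\mathcal F_n$ to $W_0^{1,2}(\Omega)\times C_c^1(S_n)\times\mathcal F_n\times\mathcal F_{n+1}$ such that $v$ is constant on $\{z\ge z_n+\ell_n\}$,
\[
\E(v,\varphi)+\int_{S_n}h\,X\varphi\d y\d z=(F-F'-F'')(\varphi)\qquad\text{for all }\varphi\in W_0^{1,2}(\Omega),
\]
and
\[
|v|_\Omega+\|h\|_{C^1}\lesssim\|F\|_n,\qquad\|F'\|_n\lesssim e^{-n\tau_n/20}\|F\|_n,\qquad\|F''\|_{n+1}\lesssim e^{-2n\tau_n}\|F\|_n.
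\]
\end{lemma}
\begin{proof}
\emph{Moving the source to $S_n$.} By the Riesz theorem there is $v^1\in W^{1,2}(\Omega_n)$, vanishing on $\partial\Omega$, with $\E_{\Omega_n}(v^1,\cdot)=F$ and $|v^1|_{\Omega_n}\le\|F\|_n$. Let $\bar v$ be its mean over $S_n$. Extend $\tilde v^1=(1-\zeta_n)v^1+\zeta_n\bar v$ by the constant $\bar v$ to $\Omega$. Then
\[
F^1:=F-\E(\tilde v^1,\cdot)=\E_{S_n}\big(\zeta_n(v^1-\bar v),\cdot\big),\qquad|F^1(\varphi)|\lesssim\|F\|_n|\varphi|_{S_n}.
\]

\emph{Cancelling the low modes.} Choose a smooth cutoff $\chi(z)\ge0$ supported in $S_n$, equal to one on $S_n'$, with $|\chi|+\lambda^{-1}|\chi'|\le C$. By Lemma \ref{lem:obs} there is a unique $\xi\in\mathcal N$ with
\[
\int_{S_n}\chi\,X\xi\,X\varphi=F^1(\varphi)\qquad(\varphi\in\mathcal N),
\]
and $\|\xi\|_{C^2(\overline{S_n})}\lesssim\|F\|_n$. Set $h=\chi X\xi$ and $F^2(\varphi)=F^1(\varphi)-\int hX\varphi$. Then $F^2$ annihilates $\mathcal N$, and $|F^2(\varphi)|\lesssim\|F\|_n|\varphi|_{S_n}$.

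\emph{Decay of the other modes.} Let $v^2$ solve the Neumann problem $\E_{Q_n}(v^2,\varphi)=F^2(\varphi)$ for all $\varphi\in W^{1,2}(Q_n)$. On either side of $S_n$, each Fourier coefficient of $v^2$ solves its homogeneous equation and has zero derivative at the end of $Q_n$. In particular, the zero mode is a constant $c_-$ on the left and a constant $c_+$ on the right. We normalize $c_-=0$.

For $\varphi\in\mathcal N$, Green's formula gives
\[
0=F^2(\varphi)=\int_{\T^2}\big[v^2\varphi_z\big]_{z_n-\ell}^{z_n+\ell}\d y.
\]
Consider a mode with $0<\max(|q|,|l|)\le24k$. If $|q|\le k/2$, the values of $\varphi_{q,l}'$ at the two ends are arbitrary. So $v^2_{q,l}$ vanishes at both ends, and hence on both sides of $S_n$. If $|q|>k/2$, then $\varphi_{q,l}'$ is zero at the left end and arbitrary at the right end. So $v^2_{q,l}$ vanishes to the right of $S_n$.

Thus $v^2-c_+$ contains only modes with $\max(|q|,|l|)>24k$ on the right, and $v^2$ contains only modes with $\max(|q|,|l|)>k/2$ on the left. Apply Lemma \ref{lem:agmon} to the two corresponding Fourier projections of $v^2$. Take $\vartheta=1/10$, $\psi=0$ on $S_n$, and slopes $20\lambda$ and $2\lambda/5$, respectively, away from $S_n$. On the outer quarters $Q^\pm=Q_n\cap\{\pm(z-z_n)>\ell/2\}$ we get
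\[
|v^2|_{Q^+}\lesssim e^{-2n\tau}\|F\|_n,\qquad|v^2|_{Q^-}\lesssim e^{-n\tau/20}\|F\|_n.
\]
Use cutoffs in $Q^\pm$ to pass from $v^2$ to the constants $c_\pm$, and extend by these constants. This gives $\tilde v^2\in W_0^{1,2}(\Omega)$. The assertions hold with
\[
v=\tilde v^1+\tilde v^2,\qquad F'=\E_{Q^-}(v^2-\tilde v^2,\cdot),\qquad F''=\E_{Q^+}(v^2-\tilde v^2,\cdot).\qedhere
\]
\end{proof}

\begin{proof}[Proof of {\rm(P)} and of Theorem \ref{thm:dead}]
Put $\omega_n=e^{-\tau_n}A_n$. Consider sequences $\mathbf F=(F_n)_{n\ge n_0}$ with $F_n\in\mathcal F_n$ and
\[
\|\mathbf F\|:=\sup_n\|F_n\|_n/\omega_n\le1.
\]
Let $(v_n,h_n,F_n',F_n'')$ be given by Lemma \ref{lem:lin}, and set
\[
v=\sum_nv_n,\qquad h=\sum_nh_n/A_n,\qquad u=u_0+v,\qquad a=\bar a+\varkappa h.
\]
The first series converges in $W^{1,2}_0(\Omega)$. For $\varphi\in W^{1,2}_0(\Omega)$,
\begin{equation}\label{eq:final}
(a\nabla u,\nabla\varphi)-(f,\varphi)=\sum_n\big(R_n+F_n-F_n'-F_n''+N_n\big)(\varphi),
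\end{equation}
where
\[
N_n(\varphi)=A_n^{-1}\int_{S_n}h_n\,\langle u_0-A_ne_n+v,\varphi\rangle\d y\d z.
\]
The right side of \eqref{eq:final} vanishes if $\mathbf F$ is a fixed point of the map
\[
\mathbf F\longmapsto\big(-R_n+F_n'+F_{n-1}''-N_n\big)_{n\ge n_0},\qquad F''_{n_0-1}=0.
\]

We estimate its terms. By \eqref{eq:res}, $\|R_n\|_n\le e^{-\tau_n}\omega_n$. Since $\omega_n/\omega_{n+1}\le e^{(n+8)\tau_n}$, Lemma \ref{lem:lin} shows that the linear map $\mathbf F\mapsto(F_n'+F_{n-1}'')$ has norm $o(1)$ as $n_0\to\infty$. For $j<n$ the function $v_j$ is constant on $S_n$. Therefore
\[
|v|_{S_n}\le\sum_{j\ge n}j^C\omega_j\|\mathbf F\|\lesssim\omega_n\|\mathbf F\|,\qquad A_n^{-1}\|h_n\|_{C^1}\lesssim e^{-\tau_n}\|\mathbf F\|.
\]
Together with \eqref{eq:res}, this gives $\|N_n\|_n\lesssim e^{-\tau_n}\omega_n$. As $N_n$ is the sum of a linear and a quadratic expression in $\mathbf F$, its Lipschitz constant on the unit ball obeys the same bound. For $n_0$ large, depending only on $\alpha$, the map is a contraction of the unit ball into itself.

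At the fixed point, $u$ solves \eqref{eq:cond} and is constant in the core. The functions $h_n/A_n$ have disjoint supports and uniformly small $C^1$ norms. Hence $a$ is positive and belongs to $C^{0,\alpha}(\overline\Omega)$. In the core it equals the smooth function $\varkappa$. Undoing the normalizations that led to \eqref{eq:start} proves (P).
\end{proof}

\subsection{Non-uniqueness for the inverse problem}
It remains to reverse the decoupling \eqref{eq:dec}.

\begin{theorem}\label{thm:nonuniq}
Let $0<\alpha<1/2$, let $g_1,\dots,g_m\in W^{1/2,2}(\partial\Omega)$, and let $B\Subset\Omega$ be a ball. There are $M$ and pairs $(D,\sigma),(\tilde D,\tilde\sigma)\in\A^\alpha_M$ that agree outside $B$, with $D\neq\tilde D$ and $\sigma\ne\tilde\sigma$, such that
\[
\sigma u_i=\tilde\sigma\tilde u_i\quad\text{in }\Omega,\qquad i=1,\dots,m.
\]
The potentials are Lipschitz continuous, and $u_i=\tilde u_i$ outside $B$.
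\end{theorem}
\begin{proof}
Take $a$, $B'$ and $w_i$ from Theorem \ref{thm:dead}, with $f_i=0$. Let $\zeta\ge0$ be a nonzero smooth function supported in a ball $B''\Subset B'$, and put $H=\zeta+\varepsilon$. Solve
\[
-\nabla\cdot(a\nabla\mu)=H\quad\text{in }\Omega,\qquad\mu=1\quad\text{on }\partial\Omega.
\]
Then $\mu\ge1$. It is Lipschitz on $\overline\Omega$, by interior Schauder estimates and an exterior sphere barrier; recall that $a=1$ near $\partial\Omega$. For $\varepsilon=0$ the strong maximum principle gives
\[
t_0:=\max_{\overline\Omega\setminus B'}\mu<\max_{\overline\Omega}\mu.
\]
We fix $\varepsilon>0$ so small that this inequality persists.

Let $G$ be smooth, with $G(t)=t$ for $t\le t_0$ and $G'(t)>1$ for $t>t_0$. Put $\tilde\mu=G(\mu)$ and $\tilde a=a/G'(\mu)$. Then $\tilde a\nabla\tilde\mu=a\nabla\mu$, and $(\tilde a,\tilde\mu)=(a,\mu)$ outside $B'$. Since $\nabla w_i=0$ in $B'$, each $w_i$ also solves the equation with coefficient $\tilde a$. Define
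\[
(D,\sigma,u_i)=(a\mu^2,\ H\mu,\ w_i/\mu),\qquad(\tilde D,\tilde\sigma,\tilde u_i)=(\tilde a\tilde\mu^2,\ H\tilde\mu,\ w_i/\tilde\mu).
\]
We have $D\nabla u_i=a(\mu\nabla w_i-w_i\nabla\mu)$, whose divergence is $Hw_i=\sigma u_i$. The same computation applies to the second triple. So both solve \eqref{eq:pde}, and both produce the data $Hw_i$.

Clearly $\sigma\ne\tilde\sigma$. If $D=\tilde D$, then $G'=G^2/t^2$ on the range of $\mu$. With $G(t_0)=t_0$ this forces $G(t)=t$, a contradiction.
\end{proof}

\begin{remark}
With $m=1$, $f_1=0$ and nonconstant $g_1$, Theorem \ref{thm:dead} shows that the exponent in Theorem \ref{thm:ucp} is sharp. It also applies to the model of \cite{CZ}, in which the solutions themselves are observed. Suppose that finitely many sources vanish on a common ball, and take $\sigma=0$ and $D=a$. Then $D$ can be changed in $B'$ without changing any observation. So in $C^{0,\alpha}$ with $\alpha<1/2$, the positivity of the source used there cannot simply be dropped.
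\end{remark}

\section{The positivity condition for smooth coefficients}\label{sec:smooth}
For smooth coefficients a common dead region is impossible, but a common critical point can always occur. The case $m=1$ of the existence of a critical point is due to \cite{ABD}.

\begin{theorem}\label{thm:smooth}
Let $g_1,\dots,g_m\in W^{1/2,2}(\partial\Omega)$ and $x_0\in\Omega$. There is a positive $a\in C^\infty(\overline\Omega)$ such that the solutions of \eqref{eq:cond} with $f_i=0$ satisfy $\nabla w_i(x_0)=0$ for all $i$. Moreover, there is an admissible pair $(D,\sigma)$, smooth in $\Omega$, such that $\nabla(u_i/u_j)(x_0)=0$ for all $i$ and all $j$ with $g_j>0$.
\end{theorem}
\begin{proof}
By linearity we may assume that the $g_i$ are linearly independent modulo constants. After a translation and a dilation, $x_0=0$ and $\TT=B_1\Subset B\Subset\Omega$ for some ball $B$. Take $a_0=\varkappa=1$. The hypothesis of Lemma \ref{lem:prep} holds. Indeed, a combination of the $U_i$ that is constant on $\partial\TT$ extends to a harmonic function in $\Omega$ that is constant in $\TT$, and hence everywhere.

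Let $\Psi_i$ be a nonzero zonal homogeneous harmonic polynomial of degree $4i$. None of its directional derivatives vanishes identically. For small $h\in C_c^\infty(\TT\setminus\{0\})$, let $\Psi_i^h$ solve the equation with coefficient $1+h$ in $\TT$ and boundary value $\Psi_i$. Put
\[
\mathcal G(h)=(\nabla\Psi_i^h(0))_{i=1}^m\in\R^{3m}.
\]
Then $\mathcal G(0)=0$. The Green function of the ball gives, for $\xi=(\xi_i)\in\R^{3m}$,
\[
\xi\cdot\mathcal G'(0)h=-\frac1{4\pi}\int_\TT h\sum_i\nabla\Psi_i\cdot\nabla\big((|x|^{-3}-1)\,\xi_i\cdot x\big)\d x.
\]
If this vanishes for all $h$, the sum vanishes identically. Its terms are homogeneous of the distinct degrees $4i-4$ and $4i-1$. Hence $\xi_i\cdot\nabla\Psi_i=0$ for each $i$, and $\xi=0$. So $\mathcal G'(0)$ is onto.

Choose a $3m$-dimensional space of functions $h$ on which $\mathcal G'(0)$ is invertible. On a small closed ball in this space, $\mathcal G$ has Brouwer degree $\pm1$ at the origin. Apply Lemma \ref{lem:prep} with this ball, and let $w^{j,h}_i$ be the solutions for the coefficient $(1+h)a_j$. Their gradients at $0$ are integrals of their traces on $\partial\TT$ against kernels that depend continuously on $h$ in $L^2$. So the continuous maps $h\mapsto c_1^{-1}(\nabla w_i^{j,h}(0))_i$ converge uniformly to $\mathcal G$. For large $j$ they have a zero, which proves the first assertion.

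For the second, define $\mu$, $D$ and $\sigma$ as in the proof of Theorem \ref{thm:nonuniq}, with $H=1$. Then $u_i/u_j=w_i/w_j$.
\end{proof}

\section{Conclusion}
We have determined the H\"older regularity at which finitely many fixed illuminations identify the diffusion and potential coefficients from the data $\sigma u_i$ in three dimensions. At the exponent $1/2$ and above, two illuminations suffice, although the usual positivity condition may fail. Below $1/2$, no finite number suffices. The same exponent is the threshold for unique continuation with scalar conductivities.

Several questions are not settled here. The stability exponent in Theorem \ref{thm:stab} depends on the vanishing order of $\nabla(u_2/u_1)$, and we do not claim that it is optimal. The bound $M$ in Theorem \ref{thm:nonuniq} depends on the illuminations, so that theorem says nothing about infinitely many illuminations. Finally, we have not analysed a discrete scheme; Theorem \ref{thm:stab} is the natural starting point for a finite element error analysis in the manner of \cite{CZ}.

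\end{document}
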